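\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\bdd}{\partial}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\title{Fox reimbedding and unavoidable 3-handles in the 4-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Scharlemann proposed to derive the Schoenflies Conjecture from the generalized Property R Conjecture by a four-dimensional version of Fox reimbedding, which would rid one side of a hypersurface of its $3$-handles. We show that for general hypersurfaces this cannot be done. There is a closed $3$-manifold, smoothly embedded in $S^4$, such that in every embedding, even a locally flat one, its fundamental group surjects onto that of neither side.
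\end{abstract}

\maketitle

\section{Introduction and preliminaries}

Fox \cite{Fo} proved that a compact connected submanifold of $S^3$ can be reimbedded so that its complement is a union of handlebodies. Scharlemann \cite{Sc} saw in this a route to the smooth Schoenflies Conjecture. Put a $3$-manifold $M \subset S^4$ in rectified critical level position, so that the equatorial $3$-sphere meets it in a Heegaard surface. If that surface bounds a handlebody in the equator, then the corresponding side of $M$ can be built without $3$-handles. If moreover $M \cong S^3$, the generalized Property R Conjecture makes that side a $4$-ball. The proposal is to reach such a position by reimbedding first one side of $M$ and then the other, as often as needed.

There were reasons to hope that this is always possible:
\begin{itemize}
\item Fox's theorem provides the reimbedding in the equator, so only its extension to the other levels is at issue.
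\item Scharlemann found two moves, Torus Unknotting and Tube Straightening, that do extend, and with them he proved the genus $3$ Schoenflies Conjecture. The proofs that they extend do not use that $M$ is a sphere.
\item Agol and Freedman \cite{AF} showed that an embedding of any $M$ with a single local maximum can be isotoped until both sides of every generic level are handlebodies.
\end{itemize}

In each of these favorable positions $\pi_1(M)$ surjects onto the fundamental group of a complementary component. Call such a component {\em epic}. Embeddings with two epic components are Hillman's bi-epic embeddings \cite{Hi}. The reimbedding strategy needs only one. We prove that even one is too much to ask.

\medskip

{\bf Theorem.} {\em There is a closed connected orientable $3$-manifold $M$ that embeds smoothly in $S^4$, but for which no locally flat embedding in any rational homology $4$-sphere has an epic complementary component.}

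\medskip

So however $M$ is reimbedded, and however much the genus is allowed to grow, both sides need $3$-handles. It also follows that $M$, although it embeds in $\mathbb{R}^4$, has no mean convex embedding there.

The theorem does not settle the Schoenflies Conjecture, nor whether generalized Property R implies it. Our $M$ is far from a sphere: its first Betti number is $382$. What the theorem shows is that no general reimbedding theorem can supply the missing step. A proof along Scharlemann's lines must use something special about $S^3$, as does the announcement of Po\'enaru \cite{Po} that Schoenflies balls are geometrically simply connected.

Here is the plan. We start with a product $\Sigma \times S^1 \subset S^4$, where $\Sigma \subset S^3$ bounds a book of $I$-bundles. We then tie knots into the hypersurface. Their signatures force any other embedding to reproduce the book in a metabelian quotient of the fundamental group of one side. An Alexander module computation shows that such a side is not epic. Two copies, joined with their sides interchanged, take care of both sides at once.

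Several ingredients are borrowed. Tying a knot and its mirror image into the two ends of an annulus is due to Cochran and Davis \cite{CD}. Overwhelming a bounded error by large $L^2$-signatures is the method of Cochran, Orr and Teichner \cite{COT2, CT}. The lifting argument in Section \ref{sec:module} is modelled on Stallings and Dwyer \cite{St, Dw}. The half-dimension argument in Section \ref{sec:book} is in the spirit of Casson and Gordon's work on fibered ribbon knots \cite{CG}.

All manifolds are orientable. Homology has rational coefficients unless others are indicated. Constructions are smooth, but the obstruction applies to topological $4$-manifolds.

\section{A surface with a symmetry of order six}

Let $S^1$ act on $S^3 \subset \CC^2$ by scalar multiplication. Choose seven pairwise independent linear forms $\ell_1, \ldots, \ell_7$. Let $E$ be the complement of invariant open tubular neighborhoods of the seven circles $\ell_i = 0$. Then $B = E/S^1$ is a sphere with seven holes. Put
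$$(m_1, \ldots, m_7) = (2,2,2,3,3,-3,-3), \qquad F = \Big\{ x \in E : \prod_i \ell_i(x)^{m_i} \in \mathbb{R}_{>0} \Big\}.$$
The product is homogeneous of degree $6$. So $F \to B$ is a regular $\ZZ/6$-cover, with deck group generated by $\psi = e^{\pi \sqrt{-1}/3}$. Its monodromy around the $i$th hole is $\pm m_i$.

\begin{lemma} \label{lem:F}
$F$ is connected, of genus $7$, with $18$ boundary circles. Those over the $i$th hole number $d_i \in \{2,3\}$ and are cyclically permuted by $\psi$. If $j \not\equiv \pm 1 \pmod 6$, then $\psi^j$ fixes a class in $H_1(F)$ that has nonzero intersection number with some other class.
\end{lemma}

\begin{proof}
The $m_i$ generate $\ZZ/6$, we have $d_i = \gcd(m_i, 6)$, and $\chi(F) = 6\chi(B) = -30$. This gives the first two statements.

If $j \not\equiv \pm 1$, then $\psi^j$ lies in $\langle \psi^2 \rangle$ or in $\langle \psi^3 \rangle$. The surface $F/\langle \psi^2 \rangle$ is a double cover of $B$ with nontrivial monodromy around four holes. The surface $F/\langle \psi^3 \rangle$ is a cyclic triple cover with nontrivial monodromy around three. Both have genus one. Take the full preimage in $F$ of a nonseparating curve.
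\end{proof}

Let $V \cong F \times [0,1]$ be the union of the surfaces $e^{\theta\sqrt{-1}}F$ for $0 \leq \theta \leq \pi/6$. It is a handlebody of genus $g = 31$. Its boundary $\Sigma$ consists of two copies $F^+, F^-$ of $F$, joined by $18$ annuli. For a point, curve or class $x$ in $F$, write $x^{\pm}$ for its copy in $F^{\pm}$. Thus $x^+$ and $x^-$ are parallel in $V$.

We also fix a finite set of test words. Let $x_1, \ldots, x_g$ be a free basis of $\pi = \pi_1(F)$. List all the elements $[x_a, x_b]$ and $x_c [x_a, x_b] x_c^{-1}$ as $h_1, \ldots, h_r$, and put
$$\cW = \{ h_1^{n_1} \cdots h_r^{n_r} : 0 \leq n_k \leq 13 \} \subset [\pi, \pi].$$

\section{The $3$-manifold and its embedding}

To {\em tie a knot $J$ into} a framed circle $\gamma$ in a $3$-manifold is to replace a tubular neighborhood $\nu\gamma$ by the exterior $E(J)$. The meridian of $J$ is glued to the framing curve of $\gamma$, and the longitude of $J$ to the meridian of $\gamma$. The usual degree one map $E(J) \to \nu\gamma$ gives a map from the new manifold to the old. It is an isomorphism on homology. Its kernel on $\pi_1$ is normally generated by the commutator subgroup of $\pi_1(E(J))$.

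\subsection*{The untied manifold}
Choose a small ball $b$ in the interior of $V$, lying over a thin collar of the seventh boundary circle of $B$. Write
$$S^4 = \big( (S^3 - \mathrm{int}\, b) \times S^1 \big) \cup (S^2 \times D^2).$$
This contains $P = \Sigma \times S^1$. Call $(S^3 - \mathrm{int}\, V) \times S^1$ the outside of $P$, and the other component the inside.

A complete system of meridians $\mu_1, \ldots, \mu_g$ of $V$ bounds disks on the inside, all in one fiber $S^3 \times \{\theta_0\}$. The circle $t = \{pt\} \times S^1$ also bounds a disk on the inside, namely $(\alpha \times S^1) \cup (\{pt\} \times D^2)$, where $\alpha \subset V$ is a short arc from $\Sigma$ to $\bdd b$ lying over the same collar. We take these $g+1$ disks to be disjoint.

Let $Q \subset S^4$ be the ambient connected sum of $P$ with $128$ standard copies of $S^1 \times S^2$. Place each so that its circle $S^1 \times \{pt\}$ bounds a disk on the inside. These $128$ circles, together with $t$ and the $\mu_a$, are the {\em disk curves} of $Q$. Their classes span a subspace $D \subset H_1(Q)$. Choose a complement $R \subset H_1(\Sigma)$ to the span of the meridians, so that $H_1(Q) = D \oplus R$.

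Take two copies $Q_1, Q_2$ and form the connected sum of pairs
$$M^0 = Q_1 \# Q_2 \subset S^4,$$
matching the inside of each copy with the outside of the other. Subscripts $1$ and $2$ will refer to the two copies. The disk curves of $Q_1$ bound disjoint disks on one side of $M^0$, and those of $Q_2$ bound disjoint disks on the other side. Also
$$H_1(M^0) = D_1 \oplus R_1 \oplus D_2 \oplus R_2.$$

\subsection*{The face curves}
The following is done in each of $P_1$ and $P_2$, and all connected sums are taken away from it. Let $B_0$ be $B$ with open boundary collars removed. Let $C_0 \subset S^2$ be a disk containing $B_0$ and missing the seventh collar. Let $I \subset S^1$ be an interval missing $\theta_0$.

For each $w \in \cW$ choose a knot $k_w \subset B_0 \times I$ homotopic to the projection of $w$. After crossing changes in $B_0 \times I$, we may assume that the $k_w$ form an unlink in the ball $C = C_0 \times I$. Give them the $0$-framing.

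The preimage of $k_w$ in $E \times I$ is a torus $T_w$, disjoint from all the disks above. Since $w$ is a loop in $F$, the cover $F \times I \to B \times I$ is trivial over $k_w$. So $T_w$ has a neighborhood $S^1 \times \nu k_w$ that meets $P$ in twelve parallel copies of $\nu k_w$. Their cores are the {\em face curves} of $w$. They are homotopic to
$$(\psi^j w)^+ \quad \mbox{and} \quad (\psi^j w)^-, \qquad j \in \ZZ/6.$$
The projection from $P$ to $B \times I$ preserves orientation on one of $F^{\pm} \times I$ and reverses it on the other.

\subsection*{The commutator curves}
Consider a pair of disk curves, $\eta$ from $Q_1$ and $\eta'$ from $Q_2$. Take new parallel copies of the two curves and of their disks. Drag $\eta'$ along an arc in $M^0$ until it crosses $\eta$ once. Thicken the union to a punctured torus in $M^0$, twisting its two bands so that the surface framings are the ones that extend over the disks. The boundary $\beta$ of this punctured torus is a {\em commutator curve}. It is homotopic to the commutator of $\eta$ with a conjugate of $\eta'$.

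Compress the punctured torus along each of the two disks in turn. This shows that $\beta$ bounds a disk on each side of $M^0$. So $\beta$ is the transverse intersection of $M^0$ with a smooth $2$-sphere. Do this for every pair $(\eta, \eta')$. The resulting spheres can be taken disjoint from each other and from the tori $T_w$. Each has a neighborhood $S^2 \times D^2$ meeting $M^0$ in $\beta \times D^2$, and this frames $\beta$.

\subsection*{Tying the knots}
A {\em family} is either a single commutator curve or the twelve face curves of one word in one $P_i$. Number the families $1, \ldots, N$ and choose a knot $J_k$ for each. If the $k$th family is a commutator curve, tie $J_k$ into it. If it consists of face curves, replace each of the twelve copies of $\nu k_w$ by a copy of $E(J_k)$, using one gluing for all twelve. This ties $J_k$ into the six curves on one face and its mirror image into the six on the other.

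Call the result $M$. Let $p: M \to M^0$ be the degree one map, and use it to identify homology groups and cohomology rings.

\begin{prop} \label{prop:embed}
For any choice of the knots $J_k$, $M$ embeds smoothly in $S^4$.
\end{prop}

\begin{proof}
For the face curves, replace each $S^1 \times \nu k_w$ by $S^1 \times E(J_k)$. This changes the hypersurface as required. It changes the ambient manifold only in the preimage of $C$ under the Hopf projection, which is a circle bundle over $C$. The new piece is a circle bundle over the manifold obtained from $C$ by tying knots into a $0$-framed unlink. That manifold is again a $3$-ball. Since $H^2(C, \bdd C; \ZZ) = 0$, the new piece is diffeomorphic to the old one rel boundary. So the ambient manifold is still $S^4$.

For a commutator curve, regard $J_k$ as lying in $S^3 \subset S^4$. There it is isotopic to the unknot by an isotopy preserving the $0$-framing, since a crossing change alters that framing by an even number. So its exterior in $S^4$ is $S^2 \times D^2$. This exterior contains $E(J_k)$ as a proper hypersurface with boundary $(\mbox{equator}) \times \bdd D^2$. The meridian is the equator and the longitude is $\{pt\} \times \bdd D^2$. Substitute this hypersurface for $\beta \times D^2$ in the neighborhood of the sphere through $\beta$.
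\end{proof}

\section{What the knots remember}

Call a countable group {\em admissible} if it has a torsion-free abelian normal subgroup with torsion-free abelian quotient. Such a group is poly-torsion-free-abelian. We need three standard facts about the von Neumann invariant $\rho(Y, \phi)$ of a closed oriented $3$-manifold $Y$ and a homomorphism $\phi: \pi_1(Y) \to \Gamma$ to an admissible group.

\begin{enumerate}
\item[(a)] There is a constant $c(Y)$ with $|\rho(Y, \phi)| \leq c(Y)$ for all $\phi$ \cite{ChG}.
\item[(b)] Suppose $Y$ bounds a compact oriented topological $4$-manifold $Z$ over which $\phi$ extends. Then $\rho(Y, \phi)$ is the difference between the $L^2$-signature and the ordinary signature of $Z$ \cite{COT1}. The second $L^2$-Betti number of $Z$ is at most $b_2(Z)$ \cite{Ch}. So $|\rho(Y, \phi)| \leq 2 b_2(Z)$.
\item[(c)] Tie $J$ into a curve $\gamma \subset Y$ and pull $\phi$ back by the degree one map. Then $\rho$ is unchanged if $\phi(\gamma) = 1$, and otherwise changes by $\rho_0(J)$, the average of the Levine--Tristram signatures of $J$ \cite{COT2, CHL}.
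\end{enumerate}

The invariant $\rho_0$ is additive, is nonzero for the trefoil, and changes sign under mirror image. We now fix the knots. Let each $J_k$ be a connected sum of so many trefoils that
\begin{equation} \label{eq:large}
|\rho_0(J_k)| > c(M^0) + 2 b_2(M^0) + 6 \sum_{l < k} |\rho_0(J_l)|.
\end{equation}

\begin{lemma}[Memory Lemma] \label{lem:memory}
Suppose $M$ bounds a compact oriented topological $4$-manifold $Z$ with $b_2(Z) \leq b_2(M)$. Let $\phi$ be a homomorphism from $\pi_1(Z)$ to an admissible group $\Gamma$. Suppose that its restriction to $\pi_1(M)$ factors through $\pi_1(M^0)$, as is automatic when $\Gamma$ is nilpotent. Then
\begin{enumerate}
\item $\phi$ kills every commutator curve, and
\item for each $w \in \cW$ and each $P_i$, $\phi$ kills equally many of the six curves $(\psi^j w)^+$ and of the six curves $(\psi^j w)^-$.
\end{enumerate}
\end{lemma}

\begin{proof}
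The remark about nilpotent groups holds because every nilpotent quotient of a knot group is cyclic.

By (c), $\rho(M, \phi) - \rho(M^0, \phi) = \sum_k e_k \rho_0(J_k)$. For a commutator curve, $|e_k|$ is $0$ or $1$ according as the curve is killed or not. For a family of face curves, $|e_k| \leq 6$ is the difference between the two counts in (2). By (a) and (b), the sum has absolute value at most $c(M^0) + 2b_2(M^0)$. If some $e_k$ were nonzero, the last such $k$ would contradict (\ref{eq:large}).
\end{proof}

\section{The homology of an arbitrary embedding}

From now on, suppose $M$ has a locally flat embedding in a rational homology $4$-sphere, with closed complementary components $Z_1$ and $Z_2$. The Mayer--Vietoris sequence gives
$$H^k(M) = H^k(Z_1) \oplus H^k(Z_2), \qquad k = 1, 2.$$
In particular the Memory Lemma applies to both components. Write $A_i = H^1(Z_i) \subset H^1(M)$.

\begin{lemma} \label{lem:split}
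The components can be numbered so that $D_2$ maps to zero in $H_1(Z_1)$ and $D_1 \oplus R_2$ maps isomorphically onto it, and so that the same holds with the subscripts $1$ and $2$ interchanged.
\end{lemma}

\begin{proof}
Let $A$ be either $A_1$ or $A_2$, and let $Z$ be the corresponding component. Let $A^0 \subset A$ consist of the classes that vanish on $H_1(P_1) \oplus H_1(P_2)$. Its codimension in $A$ is at most $2(2g+1) = 126$.

Take $a \in A^0$ and $a' \in A$. Since $a$ is supported on the $S^1 \times S^2$ summands, $a \cup a' = 0$ in $H^2(M)$, hence in $H^2(Z)$. So $(a, a')$ lifts to a homomorphism from $\pi_1(Z)$ to the rational Heisenberg group. This homomorphism kills the commutator curves, which says that
\begin{equation} \label{eq:heis}
a(\eta)\, a'(\eta') = a'(\eta)\, a(\eta') \qquad \mbox{for all } \eta \in D_1,\ \eta' \in D_2.
\end{equation}

A class in $A^0$ is determined by its restrictions to $D_1$ and $D_2$. If both restrictions are nonzero for some $a \in A^0$, then (\ref{eq:heis}) shows that $a$ spans $A^0$. Otherwise all of $A^0$ vanishes on $D_1$, or all of it vanishes on $D_2$. In every case $\dim A^0 \leq 128$. On the other hand
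$$\dim A_1^0 + \dim A_2^0 \geq 382 - 2 \cdot 126 = 130,$$
so both dimensions are at least $2$. Hence $A^0$ contains a class $a$ that vanishes on exactly one of $D_1, D_2$. By (\ref{eq:heis}), all of $A$ vanishes on that one.

Since $A_1 + A_2 = H^1(M)$, we may number the components so that $A_1$ vanishes on $D_2$ and $A_2$ vanishes on $D_1$. Then each restriction $A_i \to D_i^*$ is onto. Its kernel $K_i$ lies in the annihilator $R_1^* \oplus R_2^*$ of $D_1 \oplus D_2$, and $K_1 \oplus K_2 = R_1^* \oplus R_2^*$.

It remains to show that $K_1$ vanishes on $R_1$. For then, by symmetry and dimension, $K_1 = R_2^*$ and $K_2 = R_1^*$, which is the statement of the lemma.

Take $\xi \in K_1$. Choose $\tau, a \in A_1$ with $\tau(t_1) = 1$ and $a(t_1) = 0$, and with $a$ taking arbitrary prescribed values on the meridians of $V_1$. All three classes extend over $Z_1$, so their cup product vanishes on $[M]$. They all vanish on $t_2$, so only $P_1$ contributes to that product, and we get $\langle a \cup \xi, [\Sigma_1] \rangle = 0$. Now $\xi|\Sigma_1$ lies in the Lagrangian subspace of $H^1(\Sigma_1)$ that annihilates the meridians, and the classes $a|\Sigma_1$ span $H^1(\Sigma_1)$ modulo that subspace. So $\xi|\Sigma_1$ is orthogonal to everything, and is zero.
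\end{proof}

The situation is now symmetric in the two components. So we consider only $Z = Z_1$, and write $P, \Sigma, t$ for $P_1, \Sigma_1, t_1$.

\section{The Alexander module of a complementary component} \label{sec:module}

Write $M^0 = P \# M'$. Let $q: M \to \Sigma$ be $p$, followed by the collapse of $M'$ and the projection $P \to \Sigma$. Let $G$ be the quotient of $\pi_1(Z)$ by the normal closure of the image of $\ker q_*$. There is then a homomorphism $\pi_1(\Sigma) \to G$. By Lemma \ref{lem:split}, the meridians $\mu_1, \ldots, \mu_g$ map to a basis of $H_1(G)$.

\begin{lemma} \label{lem:bound}
If $o \in H^2(Z)$ restricts on $M$ to $q^* o'$ for some $o' \in H^2(\Sigma)$, then $o' = 0$ and $o = 0$. In particular $[\Sigma]$ maps to zero in $H_2(G)$.
\end{lemma}

\begin{proof}
Choose $\tau \in H^1(Z)$ with $\tau(t) = 1$. Then $0 = \langle \tau \cup o, [M] \rangle = \pm \langle o', [\Sigma] \rangle$. So $o' = 0$, and $o = 0$ because $H^2(Z)$ injects into $H^2(M)$. For the last statement, apply this to the classes pulled back from $G$.
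\end{proof}

Let $L \cong \ZZ^g$ be $H_1(G; \ZZ)$ modulo torsion, written multiplicatively, and let $\chi: G \to L$ be the projection. Let $\Lambda = \QQ[L]$, with augmentation ideal $\fm$ and field of fractions $K$.

For a $\Lambda$-module $S$, a {\em cocycle} is a map $y: G \to S$ with $y(hh') = y(h) + \chi(h) y(h')$. Equivalently, $(y, \chi)$ is a homomorphism $G \to S \rtimes L$. Note that $S \rtimes L$ is admissible whenever $S$ is countable. There is a universal cocycle $z: G \to \cA$. Here $\cA$, the {\em Alexander module}, is the augmentation ideal of $\ZZ G$ tensored over $\ZZ G$ with $\Lambda$. It is finitely generated, and cocycles with values in $S$ correspond to elements of $\mathrm{Hom}_\Lambda(\cA, S)$. The cocycle $\chi - 1$ corresponds to a surjection $\delta: \cA \to \fm$.

\begin{prop} \label{prop:rank}
The rank of $\cA$ is at least $g$.
\end{prop}

\begin{proof}
We show that, for each $k \geq 1$, every cocycle $y: G \to \Lambda/\fm^k$ lifts to a cocycle $G \to \Lambda/\fm^{k+1}$. This suffices. For then a basis of $H^1(G)$ lifts to $g$ cocycles with values in the completion $\hat\Lambda$, and by Nakayama's lemma these define a surjection $\cA \otimes \hat\Lambda \to \hat\Lambda^g$.

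Regard $y$ as a cocycle on $\pi_1(Z)$. The obstruction to lifting it there is a Bockstein class in $H^2(Z) \otimes \fm^k/\fm^{k+1}$. On $M$ this class is pulled back from $\Sigma$, so it vanishes by Lemma \ref{lem:bound}. Let $y': \pi_1(Z) \to \Lambda/\fm^{k+1}$ be a lift. We will alter $y'$ so that it descends to $G$.

The group $(\Lambda/\fm^{k+1}) \rtimes L$ is nilpotent. So on $\pi_1(M)$ the cocycle $y'$ factors through $\pi_1(M^0) = \pi_1(P) * \pi_1(M')$. On $\langle t \rangle$ and on $\pi_1(M')$ it is a homomorphism to $\fm^k/\fm^{k+1}$. By Lemma \ref{lem:split} we can subtract an element of $H^1(Z) \otimes \fm^k/\fm^{k+1}$ so that $y'$ vanishes on $t$, on the $128$ other circles of $Q_1$ that lie in $M'$, and on $R_2$. It is now enough to show that $y'(\eta') = 0$ for each disk curve $\eta'$ of $Q_2$.

To see this, lift once more. On $\pi_1(P)$ the cocycle $y'$ is pulled back from $\Sigma$. On $\pi_1(M')$ it is a homomorphism to a rational vector space, so it lifts to a homomorphism to $\fm^k/\fm^{k+2}$. Hence the next Bockstein class is again pulled back from $\Sigma$ on $M$, and again it vanishes. Let $y'': \pi_1(Z) \to \Lambda/\fm^{k+2}$ be a lift of $y'$.

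Apply the Memory Lemma to $(y'', \chi)$ and the commutator curve of the pair $(\mu_1, \eta')$. Since $\chi(\eta') = 1$, the value of $y''$ on this curve is a unit times $(\chi(\mu_1) - 1)\, y''(\eta')$. Thus
$$(\chi(\mu_1) - 1)\, y'(\eta') = 0 \quad \mbox{in } \fm^{k+1}/\fm^{k+2}.$$
The graded ring $\bigoplus \fm^n/\fm^{n+1}$ is a polynomial ring, and $\chi(\mu_1) - 1$ is nonzero in $\fm/\fm^2$. So $y'(\eta') = 0$.
\end{proof}

\section{Epic components and books of $I$-bundles} \label{sec:book}

Throughout this section we assume that $Z$ is epic, so that $\pi_1(\Sigma) \to G$ is onto. The aim is a contradiction.

\begin{lemma} \label{lem:proj}
$\cA$ is projective of rank $g$. The kernel of $\chi$ on $H_1(\Sigma)$ is Lagrangian. The images of $\pi_1(F^+)$ and $\pi_1(F^-)$ in $L$ each have rank at least $7$.
\end{lemma}

\begin{proof}
Let $\omega: L \to \CC^*$ be a nontrivial character. By Proposition \ref{prop:rank},
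$$\dim H^1(G; \CC_\omega) = \dim (\cA \otimes \CC_\omega) - 1 \geq g - 1,$$
and likewise for $\omega^{-1}$. These two cohomology groups inject into $H^1(\Sigma; \CC_\omega)$ and $H^1(\Sigma; \CC_{\omega^{-1}})$, which are dual spaces of dimension $2g - 2$. Their images are orthogonal, because $[\Sigma]$ vanishes in $H_2(G)$. So both have dimension exactly $g - 1$.

Thus $\cA \otimes \CC_\omega$ has dimension $g$ for each $\omega \neq 1$, and we already know this for $\omega = 1$. A finitely generated $\Lambda$-module whose fibers have constant dimension is projective.

In the same way $H^1(G)$ is an isotropic subspace of $H^1(\Sigma)$ of dimension $g$, so its annihilator is Lagrangian. Finally, $H_1(F^\pm)$ contains a symplectic subspace of dimension $14$, and this meets a Lagrangian in dimension at most $7$.
\end{proof}

We will use the following observation twice.

\begin{lemma} \label{lem:abelian}
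Let $\Pi$ be a group with a nontrivial homomorphism $\chi: \Pi \to L$, and let $y: \Pi \to \cA$ be a cocycle that vanishes on $[\Pi, \Pi]$. Then $y(h) = (\chi(h) - 1) v$ for some $v \in \cA \otimes K$. If $\chi(\Pi)$ has rank at least $2$, then $v \in \cA$.
\end{lemma}

\begin{proof}
The equation $y(hh') = y(h'h)$ reads $(\chi(h) - 1) y(h') = (\chi(h') - 1) y(h)$, and this gives $v$. The same argument applies to $K$-valued cocycles. If $\chi(h)$ and $\chi(h')$ are independent, then $\chi(h) - 1$ and $\chi(h') - 1$ are coprime in the unique factorization domain $\Lambda$. Both multiply $v$ into $\cA$, which is a summand of a free module. So $v \in \cA$.
\end{proof}

Let
$$\mathcal{G} = \{ (m, a) \in \cA \rtimes L : \delta(m) = a - 1 \}.$$
This is a subgroup of $\cA \rtimes L$, and it contains the image of $\Phi = (z, \chi)$. After choosing base paths, let $\phi_j^{\pm}: \pi \to G$ be induced by $x \mapsto (\psi^j x)^{\pm}$.

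\begin{prop} \label{prop:conj}
There are $j = \pm 1$ and $s \in \mathcal{G}$ such that $\Phi\phi_0^+(x) = s\, \Phi\phi_j^-(x)\, s^{-1}$ for all $x \in \pi$.
\end{prop}

\begin{proof}
{\bf Step 1:} {\em The test words.}

Fix $w \in \cW$, and let $C_j^{\pm}$ be the submodule of $\cA$ generated by $z\phi_j^{\pm}(w)$. For any submodule $S \subset \cA$, the homomorphism $\pi_1(Z) \to (\cA/S) \rtimes L$ kills $(\psi^j w)^{\pm}$ exactly when $C_j^{\pm} \subset S$. So, by the Memory Lemma, every $S$ contains equally many of the $C_j^+$ and of the $C_j^-$.

Apply this with $S$ running through these twelve submodules, and use induction on inclusion. It follows that the two lists $(C_j^+)$ and $(C_j^-)$ agree up to order. Since $\cA$ is torsion-free,
\begin{equation} \label{eq:unit}
z\phi_0^+(w) = \lambda\, z\phi_j^-(w) \quad \mbox{for some } j \mbox{ and some unit } \lambda \in \Lambda.
\end{equation}
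At this point $j$ and $\lambda$ may depend on $w$. The same statement holds with the two faces interchanged.

\medskip

{\bf Step 2:} {\em A rank estimate.}

Let $r^{\pm}$ be the dimension of the $K$-span of the elements $z\phi_0^{\pm}(h_k)$ in $\cA \otimes K$. The $K$-valued cocycles on $G$ form a space of dimension $31$. Those that vanish on all the $\phi_0^{\pm}(h_k)$ form a subspace of dimension at least $31 - r^+ - r^-$.

The $h_k$ normally generate $[\pi, \pi]$. So, as in Lemma \ref{lem:abelian}, such a cocycle restricts to a coboundary on each of $F^+$ and $F^-$. The two faces are joined along $18$ annuli, so by Mayer--Vietoris the kernel of
$$H^1(\Sigma; K) \to H^1(F^+; K) \oplus H^1(F^-; K)$$
has dimension at most $18$. Allowing one more dimension for the coboundaries, we get $31 - r^+ - r^- \leq 19$.

So one of $r^{\pm}$ is at least $2$. The conclusion of the proposition is symmetric in the two faces, so we may assume that $r^+ \geq 2$.

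\medskip

{\bf Step 3:} {\em One $j$ and one $\lambda$ serve for all words.}

Define linear maps $U, U_j: K^r \to \cA \otimes K$ by
$$U(n) = \sum_k n_k\, z\phi_0^+(h_k), \qquad U_j(n) = \sum_k n_k\, z\phi_j^-(h_k).$$
For $n \in \{0, \ldots, 13\}^r$ these are the values of $z\phi_0^+$ and $z\phi_j^-$ on the corresponding word of $\cW$.

For each $j$ such that $U(n) \wedge U_j(n)$ is not identically zero, choose a nonzero coordinate of it. This is a quadratic polynomial in $n$. Multiply these polynomials together, and multiply by a nonzero coordinate of $U(n)$. The product is a nonzero polynomial of degree at most $13$, so it is nonzero at some $n^0 \in \{0, \ldots, 13\}^r$.

Take $j$ and $\lambda$ as in (\ref{eq:unit}) for the word with exponents $n^0$. Then $U(n^0) = \lambda U_j(n^0) \neq 0$, so the choice of $n^0$ forces $U(n) \wedge U_j(n) = 0$ for every $n$. Thus $U_j(n) = c(n) U(n)$ for a scalar $c(n)$ whenever $U(n) \neq 0$. If $U(n)$ and $U(n')$ are independent, then $c(n) = c(n + n') = c(n')$. Since $U$ has rank at least $2$, $c$ is constant. Therefore $U = \lambda U_j$.

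\medskip

{\bf Step 4:} {\em The conjugating element.}

Choose $h = [x_a, x_b]$ with $z\phi_0^+(h) \neq 0$. Comparing the values on $h$ and on $x_c h x_c^{-1}$ shows that $\chi\phi_0^+(x_c) = \chi\phi_j^-(x_c)$ for every $c$. Write $\chi$ for this common homomorphism on $\pi$.

Then $z\phi_0^+ - \lambda z\phi_j^-$ is a cocycle on $\pi$. It vanishes on all the $h_k$, hence on $[\pi, \pi]$. By Lemmas \ref{lem:proj} and \ref{lem:abelian},
$$z\phi_0^+(x) = \lambda\, z\phi_j^-(x) + (1 - \chi(x))\, v \quad \mbox{for some } v \in \cA.$$
Applying $\delta$ gives $\delta(v) = \lambda - 1$, so $\lambda \equiv 1$ modulo $\fm$. The units of $\Lambda$ are the nonzero rational multiples of elements of $L$, so $\lambda \in L$. Hence $s = (v, \lambda)$ lies in $\mathcal{G}$, and the displayed equation is the required conjugacy.

\medskip

{\bf Step 5:} {\em $j = \pm 1$.}

Otherwise take the class $x \in H_1(F)$ given by Lemma \ref{lem:F}. The class $x^+ - x^- = x^+ - (\psi^j x)^-$ is killed by $\chi$. It is nonzero in $H_1(\Sigma)$, since it has nonzero intersection number with some class in $F^+$. It bounds in $V$, so it lies in the span of the meridians. But $\chi$ is injective on that span, a contradiction.
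\end{proof}

\begin{prop} \label{prop:notepic}
$Z$ is not epic.
\end{prop}

\begin{proof}
Continue to suppose that it is, and take $j$ and $s$ from Proposition \ref{prop:conj}. Form a complex $Y^\circ$ by attaching $F \times [0,1]$ to $\Sigma$, with $(x, 1)$ glued to $x^+$ and $(x, 0)$ glued to $(\psi^j x)^-$. Its fundamental group is generated by $\pi_1(\Sigma)$ and a stable letter. Sending that letter to $s$ extends $\Phi = (z, \chi)$ to a homomorphism $\pi_1(Y^\circ) \to \mathcal{G}$.

The $18$ annuli $\bdd F \times [0,1]$ and the $18$ annuli of $\Sigma$ between the two faces fit together into tori. Since $j = \pm 1$, there is exactly one torus $\mathcal{T}_i$ for the $i$th hole of $B$, made of $d_i$ annuli of each kind.

\medskip

{\bf Claim:} {\em $\chi$ is nontrivial on $\pi_1(\mathcal{T}_i)$.}

Let $c$ be the core of one of the annuli of $\Sigma$ in $\mathcal{T}_i$. We may suppose that $\chi(c) = 1$. Then $c$ lies in the Lagrangian $\ker \chi$. So intersection number with $c$ on $\Sigma$ factors as $f \circ \chi$ for a homomorphism $f: L \to \ZZ$.

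Let $c^*, e \in H^1(Y^\circ; \ZZ)$ be dual to $c$ and to $F \times \{\frac12\}$ respectively. The class $e$ generates the kernel of restriction to $\Sigma$, so $f \circ \chi = c^* + ke$ for some integer $k$. On a loop that runs once around $\mathcal{T}_i$, crossing each annulus once, this class takes the value $\pm 1 \pm k d_i$. That is nonzero because $d_i \geq 2$, and the claim follows.

\medskip

By Lemma \ref{lem:abelian}, on $\pi_1(\mathcal{T}_i)$ we have $z(h) = (\chi(h) - 1) v_i$. Applying $\delta$ gives $\delta(v_i) = 1$, so $v_i \notin \cA$. By the same lemma, $\chi(\pi_1(\mathcal{T}_i))$ has rank exactly one. So some simple essential curve on $\mathcal{T}_i$ is killed by $\chi$, and therefore by $\Phi$. Fill in each $\mathcal{T}_i$ with a solid torus having this curve as meridian. Then $\Phi$ extends over the resulting space $Y$.

Now $Y$ is a book of $I$-bundles: it is $F \times [0,1]$ with seven solid tori attached along $\bdd F \times [0,1]$. Its Euler characteristic is that of $F$, namely $1 - g$. It is homotopy equivalent to a complex with one vertex, $g + 1$ edges and one $2$-cell.

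The values of $z$ on the edges define a map $\Lambda^{g+1} \to \cA$. It is onto, because $z(\pi_1(\Sigma))$ generates $\cA$. As $\cA$ is projective of rank $g$, the kernel is a direct summand of rank one. Since $\Lambda$ is a unique factorization domain, that summand is free, generated by a unimodular vector $u$. The boundary of the $2$-cell lies in this kernel, so it equals $\Delta u$ for some $\Delta \in \Lambda$. Consequently the set
$$\Omega = \{ \omega \in \mathrm{Hom}(L, \CC^*) : H_2(Y; \CC_\omega) \neq 0 \}$$
is the zero set of $\Delta$. It is either empty or of codimension at most one. We show that it is neither.

Let $\mathcal{B}$ be the union of the seven solid tori. There is an exact sequence
\begin{equation} \label{eq:book}
0 \to H_2(Y; \CC_\omega) \to H_2(F, \bdd F; \CC_\omega) \to H_1(\mathcal{B}; \CC_\omega).
\end{equation}
The middle term vanishes unless $\omega$ is trivial on $\pi_1(F)$. By Lemma \ref{lem:proj}, then, $\Omega$ has codimension at least $7$.

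It remains to see that $\Omega$ is nonempty. If $H_2(Y) \neq 0$, it contains the trivial character. Otherwise $b_1(Y) = g$, so $\chi$ identifies $H_1(Y; \ZZ)$ modulo torsion with $L$. Map $Y$ to the graph with one vertex for $F \times [0,1]$, one vertex for each solid torus, and one edge for each of the $18$ attaching annuli. Label the $d_i$ edges at the $i$th solid torus by the $d_i$th roots of unity. The labels define a character of the first homology of the graph. That group is free abelian, so the pullback to $Y$ is a character $\omega$ of $L$.

This $\omega$ is trivial on $F$ and on each solid torus. The $d_i$ boundary circles of $F$ on $\mathcal{T}_i$ are parallel and coherently oriented. So the $i$th coordinate of the image of $[F]$ in (\ref{eq:book}) is a multiple of the sum of the $d_i$th roots of unity, which is zero. Hence $\omega \in \Omega$. This is the contradiction we sought.
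\end{proof}

\section{The failure of Fox reimbedding in $S^4$}

\begin{thm} \label{thm:main}
The $3$-manifold $M$ embeds smoothly in $S^4$. For every locally flat embedding of $M$ in a rational homology $4$-sphere, and for each closed complementary component $Z$, the homomorphism $\pi_1(M) \to \pi_1(Z)$ fails to be surjective.
\end{thm}

\begin{proof}
The embedding is given by Proposition \ref{prop:embed}. Given any other embedding, number its complementary components as in Lemma \ref{lem:split}. Proposition \ref{prop:notepic} shows that $Z_1$ is not epic. The same argument, with $P_2$ in place of $P_1$, shows that $Z_2$ is not epic.
\end{proof}

\begin{cor} \label{cor:handles}
In no locally flat embedding of $M$ in $S^4$ does either complementary component have the homotopy type of a $2$-complex. In a smooth embedding, every handle structure on either component contains a $3$-handle.
\end{cor}

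\begin{proof}
By the theorem, the preimage of $M$ in the universal cover of a component $Z$ is disconnected. So
$$H^3(Z; \ZZ[\pi_1 Z]) \cong H_1(Z, M; \ZZ[\pi_1 Z]) \neq 0,$$
and both statements follow.
\end{proof}

\begin{cor}
In no rectified critical level embedding of $M$, of any genus, does the middle surface bound a handlebody in the equatorial $3$-sphere. In particular, no sequence of reimbeddings of the two sides of $M$ leads to such a position.
\end{cor}

\begin{proof}
Let $Z$ be a complementary component, and let $Z^*$ be its intersection with the equator. By the rising water rule \cite[Section 4]{Sc}, applied upward and downward from the equator, $Z$ is obtained from $Z^* \times I$ by attaching handles of index at least $2$. So $\pi_1(Z^*) \to \pi_1(Z)$ is onto. If $Z^*$ were a handlebody, then $\pi_1(\bdd Z^*)$ would surject onto $\pi_1(Z^*)$. Since $\bdd Z^* \subset M$, the component $Z$ would be epic.
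\end{proof}

The conclusion also rules out the geometric conditions that are known to eliminate $3$-handles.

\begin{cor}
Although $M$ embeds smoothly in $\mathbb{R}^4$, it bounds no strictly mean convex compact domain in $\mathbb{R}^4$ or in the round $S^4$, and no strictly pseudoconvex compact domain in $\CC^2$.
\end{cor}

\begin{proof}
Such a domain has the homotopy type of a $2$-complex, by \cite{Sh} in the mean convex case and by the Andreotti--Frankel argument \cite[Section 7]{Mi} in the pseudoconvex case. This contradicts Corollary \ref{cor:handles}.
\end{proof}

\end{document}
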